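\documentclass[reqno]{amsart}
\usepackage[paper=letterpaper,margin=.9in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\cx}{\leq_{\mathrm{cx}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

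\begin{document}
\title{Stationary distributions of stochastic vertex models without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the stationary distributions of every stochastic vertex model whose weights are positive and monotone for the height function. The spins are arbitrary, and no integrability or product structure is assumed. There is exactly one extremal stationary distribution at each density. It attracts all translation invariant initial data of that density, and its particle counts have Gaussian concentration. We then extend the method to monotone Lipschitz growth models in any dimension, and obtain stationary distributions of every slope with roughness exponent at most $1/2$. In particular, nearest-neighbor $K$-exclusion and misanthrope processes have an equilibrium at every density. This settles the nearest-neighbor case of a problem stated by Bahadoran, Guiol, Ravishankar and Saada. The main tool is a convex order inequality, proved by letting the noise depend on the height.
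\end{abstract}
\maketitle

\section{Introduction}
A system that conserves only its number of particles is expected to have one equilibrium for each density. This is the starting assumption of hydrodynamics and of the Kardar--Parisi--Zhang (KPZ) scaling theory, see for example \cite[Section 2]{Spo12}. It can be confirmed when the equilibria are explicit, as they are for the stochastic six vertex (S6V) model and its integrable higher spin versions \cite{Agg20, Lin23}. Without a formula, compactness still produces a stationary distribution with any prescribed mean, but that distribution might be a mixture of two phases with different densities. This paper rules out such phase separation for monotone models, and deduces a complete classification for monotone stochastic vertex models.

\subsection{Monotone stochastic vertex models}
Fix $I, J \in \ZZ_{\geq 1}$. A vertex of $\ZZ^2$ receives $i_1$ lines from below and $j_1$ lines from the left. It sends $i_2$ lines up and $j_2$ lines to the right with probability $\LL(i_1, j_1; i_2, j_2)$. Here $\LL$ is a stochastic matrix indexed by $\{0, \dots, I\} \times \{0, \dots, J\}$. For $k \in \ZZ$, let
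\begin{equation*}
p_{i, j}(k) := \sum_{i_2} \sum_{j_2 \geq k} \LL(i, j; i_2, j_2)
\end{equation*}
be the probability that at least $k$ lines leave to the right.

\begin{defin}[Monotone weights]\label{def:monotone}
We call $\LL$ \emph{monotone} if the following hold.
\begin{enumerate}[leftmargin=2em, label=(\roman*)]
\item $\LL(i_1, j_1; i_2, j_2) > 0$ if and only if $i_1 + j_1 = i_2 + j_2$.
\item For all $k \in \ZZ$, each of the three inequalities
\begin{equation}\label{eq:monotone}
p_{i, j}(k) \leq p_{i, j+1}(k), \qquad p_{i, j+1}(k) \leq p_{i+1, j}(k), \qquad p_{i+1, j}(k) \leq p_{i, j}(k-1)
\end{equation}
holds whenever its indices are in range.
\end{enumerate}
We denote the smallest positive entry of $\LL$ by $\kappa$.
\end{defin}

The first and third inequalities say that each output increases with the input facing it. The second says that moving an input line from the left edge to the bottom edge increases the output to the right. Together they say that the height of the upper right face is stochastically increasing in the heights of the other three faces, see Section \ref{sec:rule}.

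\begin{remark}\label{rmk:examples}
For $I = J = 1$ we have the S6V model \cite{GS92, BCG16}, with $b_1 = \LL(1, 0; 1, 0)$ and $b_2 = \LL(0, 1; 0, 1)$ in $(0, 1)$. It is monotone when $b_1 + b_2 \leq 1$. For general $I, J$, take any function $\psi: \ZZ^3 \to (0, 1)$ that is strictly increasing in each variable, and set
\begin{equation*}
p_{i, j}(k) = \psi(i - k, -k, i + j - k) \qquad \text{for } \max(0, i + j - I) < k \leq \min(J, i + j).
\end{equation*}
These values are the free parameters of $\LL$, and every inequality in \eqref{eq:monotone} that involves one of them is strict. So the monotone matrices have non-empty interior among all stochastic matrices that conserve lines. No algebraic relation among the weights is imposed.
\end{remark}

We read the horizontal axis as space and the vertical axis as time. Let $g_t(x)$ be the number of lines that enter $(x, t)$ from below. We think of them as particles and say that $x$ has $I - g_t(x)$ \emph{holes}. Sampling the vertices of row $t$ from left to right turns $g_t$ into $g_{t+1}$. This defines a Feller chain on $\GG := \{0, \dots, I\}^{\ZZ}$, also when there is no leftmost particle (Section \ref{sec:infinite}). We write $\TT$ for its transition kernel.

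\subsection{Main results}
Let $\II$ be the set of stationary distributions of $\TT$, let $\II_e$ be the set of its extreme points, and let $\PP$ be the set of translation invariant probability measures on $\GG$. Put $S_n := \sum_{x = 1}^n g(x)$. We say that $\mu \in \PP$ has \emph{density} $\rho$ if $S_n/n \to \rho$ almost surely under $\mu$.

\begin{theorem}\label{thm:main}
Let $\LL$ be monotone. For every $\rho \in [0, I]$ there is a unique $\nu_\rho \in \II \cap \PP$ of density $\rho$, and
\begin{equation*}
\II_e = \{\nu_\rho\}_{\rho \in [0, I]}.
\end{equation*}
If $\mu \in \PP$ has density $\rho$, then $\mu \TT^t \to \nu_\rho$ weakly as $t \to \infty$. Each $\nu_\rho$ is mixing under translations, and $\rho \mapsto \nu_\rho$ is weakly continuous and stochastically increasing.
\end{theorem}

We have no formula for $\nu_\rho$. Nevertheless, its fluctuations are at most of the order of those of a product measure.

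\begin{theorem}\label{thm:concentration}
Let $\LL$ be monotone and set $M := 3I + 2\lceil 1/\kappa \rceil$. For all $\rho \in [0, I]$, $n \geq 1$ and $r \geq 0$,
\begin{equation*}
\Var_{\nu_\rho}(S_n) \leq \frac{M^2 n}{4}, \qquad \nu_\rho\big(|S_n - \rho n| \geq r\big) \leq 2 \exp\Big(-\frac{2r^2}{M^2 n}\Big).
\end{equation*}
\end{theorem}

\subsection{Extension to continuous time and higher dimensions}\label{sec:extension}
Fix $d, I \in \ZZ_{\geq 1}$ and let
\begin{equation*}
\Omega := \big\{h: \ZZ^d \to \ZZ \;:\; 0 \leq h(x - e_i) - h(x) \leq I \text{ for all } x \in \ZZ^d,\ 1 \leq i \leq d\big\}.
\end{equation*}
Every integer-valued Lipschitz function has this form, for some $I$, after a linear function is subtracted.

\begin{defin}[Monotone growth model]\label{def:growth}
Let $c_+, c_-: \Omega \to [0, \infty)$ depend on finitely many increments of $h$, with $c_\pm(h) = 0$ whenever $h \pm \mathbf{1}_{\{0\}} \notin \Omega$. Assume that
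\begin{equation}\label{eq:growthmono}
h \leq h' \text{ and } h(0) = h'(0) \quad \Longrightarrow \quad c_+(h) \leq c_+(h') \text{ and } c_-(h) \geq c_-(h').
\end{equation}
In the associated growth model, $h(x)$ changes to $h(x) \pm 1$ at rate $c_\pm(h(x + \cdot))$.
\end{defin}

Examples are the single-step model ($I = 1$) and the restricted solid-on-solid model of \cite{KK89} ($I = 2$), with arbitrary constant rates of deposition and evaporation. A stationary distribution of a growth model will always mean one for its increments. We write $X \cx Y$ if $\EE \phi(X) \leq \EE \phi(Y)$ for all convex $\phi: \mathbb{R} \to \mathbb{R}$.

\begin{theorem}\label{thm:growth}
For every monotone growth model and every $\rho \in [0, I]^d$, there is a translation invariant stationary distribution under which
\begin{equation}\label{eq:binomial}
h(0) - h(x) \cx I \sum_{i = 1}^d \sgn(x_i) B_i \qquad \text{for all } x \in \ZZ^d,
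\end{equation}
where the $B_i \sim \mathrm{Bin}(|x_i|, \rho_i/I)$ are independent. In particular,
\begin{equation*}
\Var\big(h(x) - h(0)\big) \leq \sum_{i = 1}^d \rho_i (I - \rho_i) |x_i|,
\end{equation*}
and almost surely $h(0) - h(x) = \rho \cdot x + o(|x|)$ as $|x| \to \infty$.
\end{theorem}

No irreducibility is assumed. The bound is attained by the asymmetric simple exclusion process (ASEP).

Now consider the nearest-neighbor misanthrope process on $\GG$. A particle jumps from $x$ to $x \pm 1$ at rate $r_\pm \mathsf{b}(g(x), g(x \pm 1))$. Here $r_\pm \geq 0$, the function $\mathsf{b} \geq 0$ is non-decreasing in its first argument and non-increasing in its second, and $\mathsf{b}(0, \cdot) = \mathsf{b}(\cdot, I) = 0$. The choice $\mathsf{b}(i, j) = \mathbf{1}_{\{i > 0,\, j < I\}}$ gives the $K$-exclusion process with $K = I$. Let $\mathcal{R}$ be the set of means $\EE g(0)$ of the extreme points of the set of translation invariant stationary distributions. By \cite[Proposition 3.1]{BGRS06}, if $r_+$, $r_-$ and $\mathsf{b}(1, I-1)$ are positive, then $\mathcal{R}$ is closed and each $\rho \in \mathcal{R}$ corresponds to exactly one extreme point. Whether $\mathcal{R}$ is the whole interval is stated as an open problem, for jumps of finite range, in \cite[Section 2.3]{BGRS06}.

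\begin{cor}\label{cor:misanthrope}
For every nearest-neighbor misanthrope process, $\mathcal{R} = [0, I]$. If $r_+$, $r_-$ and $\mathsf{b}(1, I-1)$ are positive, then the extreme point with mean $\rho$ satisfies $\Var(S_n) \leq \rho(I - \rho) n$ for all $n$.
\end{cor}

\begin{remark}\label{rmk:limits}
Our proofs need the order of height functions to be preserved exactly. They do not cover jumps beyond nearest neighbors, or vertex weights that violate the second inequality in \eqref{eq:monotone}, such as the S6V model with $b_1 + b_2 > 1$. Also, Theorem \ref{thm:main} concerns the fixed frame. In a moving frame or in continuous time there can be stationary distributions that are not translation invariant, such as the blocking measures of \cite{Lig76, Lin23}, and we do not classify those.
\end{remark}

\subsection{The proof idea}
The main difficulty is to construct a stationary distribution whose density is a given constant. We work on a ring with a fixed number of particles and show that, in stationarity,
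\begin{equation}\label{eq:idea}
S_{n+1} \cx S_n + Z,
\end{equation}
where $Z$ is independent of $S_n$ and is bounded uniformly in the size of the ring. Iterating \eqref{eq:idea} gives a variance bound that survives the infinite volume limit and excludes phase separation.

To prove \eqref{eq:idea}, we take two interfaces. One is stationary, and the other is its translate by one site, raised by a constant $R$. Up to this constant, $S_{n+1}$ is the height of the second interface at one site minus the height of the first one $n$ sites away. We run both interfaces with a common noise that \emph{depends on the height modulo $M$}. At nearby heights the noise is so strongly correlated that the dynamics is still monotone, but at distance $R$ it is independent. Hence in the first step the two interfaces move independently, whereas they would have to move together to remain translates of each other. This can only increase the expectation of a convex function of the height difference, and monotonicity carries the inequality to all later steps. Eventually the interfaces merge modulo $M$. The same height difference is then $S_n$ plus a bounded random constant, which the shape of the interface forgets.

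The remaining steps use the basic coupling. We show that discrepancies of opposite signs can always be made to annihilate. This gives uniqueness and convergence. To see that every stationary distribution is translation invariant, we couple it with its shift and show that the current of discrepancies vanishes at $-\infty$, and therefore everywhere.

\subsection{Related literature}
Liggett \cite{Lig76} classified the stationary distributions of ASEP by coupling. For the S6V model, the translation invariant ones were found by Aggarwal \cite{Agg20}. Lin \cite{Lin23} removed translation invariance, treated a moving frame, and extended the fixed frame result to the higher spin model of \cite{CP16} by fusion. All these works compare an unknown measure with explicit product measures of every density. Section \ref{sec:coupling} follows their strategy, including the device, taken from \cite{BLM02, Lin23}, of coupling a measure with its shift.

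Misanthrope processes have product equilibria under the algebraic conditions of \cite{Coc85}. Without these, uniqueness at a given density and hydrodynamic limits are known \cite{Sep99, Rez01, BGRS06, GS10}, and convergence theorems similar to ours go back to Ekhaus and Gray and to \cite{Rez01}, see the discussion in \cite[Section 3]{BGRS06}. These results allow for gaps in $\mathcal{R}$; see also \cite[Section 4.2]{BB18}. The same issue arises for fixed points of queues \cite{MP03}. For $d \geq 2$, irreversible growth models with explicit stationary distributions were studied in \cite{Ton17}. For Gibbs measures with monotone conditional distributions, concentration as in Theorem \ref{thm:growth} follows from a martingale argument \cite{CEP96}, which is not available here.

There has been rapid recent progress on non-integrable models that are defined by optimal paths. Differentiability of the limit shape, the counterpart of the absence of gaps, was obtained for planar first passage percolation with gamma weights in \cite{Ope26} and for planar last passage percolation in \cite{JRS26}. According to \cite[Section 1]{KSZ26}, preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang report convergence to the directed landscape for certain such models, with a Brownian limit for Busemann increments in last passage percolation. We know these preprints only through that account. Our models are not assumed to have a variational formula or a concave flux. Negative dependence as a substitute for independence is studied in \cite{BS26} for exponential last passage percolation, and \cite{KSZ26} treats non-integrable recursions that have product equilibria by construction.

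Finally, the comparison of joint moves with independent moves in Section \ref{sec:convex} is the mechanism behind Harris's correlation inequality \cite{Har77}. What we add is to apply it to an interface and its translate, through noise that depends on the height.

\subsection*{Outline}
Section \ref{sec:pre} introduces the height function and the basic coupling. Section \ref{sec:convex} proves the convex order inequality in an abstract form. In Section \ref{sec:ring} we apply it on a ring and construct a stationary distribution of every density. Section \ref{sec:coupling} completes the proofs of Theorems \ref{thm:main} and \ref{thm:concentration}. Section \ref{sec:growth} proves Theorem \ref{thm:growth} and Corollary \ref{cor:misanthrope}, and uses only Section \ref{sec:convex}.

\subsection*{Notations}
Inequalities between functions are pointwise. We write $\tau_y f := f(y + \cdot)$ and $\tau := \tau_1$. Intervals of sites are intervals of integers. In Sections \ref{sec:pre}, \ref{sec:ring} and \ref{sec:coupling}, $\LL$ is a fixed monotone matrix.

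\section{Some preliminaries}\label{sec:pre}
\subsection{The height function}\label{sec:rule}
We assign integer heights to the faces of $\ZZ^2$. The height drops by one for each vertical line crossed from left to right, and rises by one for each horizontal line crossed upwards, see Figure \ref{fig:faces}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\draw[thick] (-2.2, 0) -- (2.2, 0);
\draw[thick] (0, -1) -- (0, 1);
\draw[fill] (0, 0) circle (0.06);
\node at (0, -1.3) {$i_1$};
\node at (0, 1.3) {$i_2$};
\node at (-2.5, 0) {$j_1$};
\node at (2.5, 0) {$j_2$};
\node at (-1.1, -0.5) {$a$};
\node at (1.1, -0.5) {$b = a - i_1$};
\node at (-1.1, 0.5) {$c = a + j_1$};
\node at (1.4, 0.5) {$b + j_2 = c - i_2$};
\end{tikzpicture}
\caption{The heights of the four faces around a vertex.}
\label{fig:faces}
\end{figure}

Call $(a, b, c) \in \ZZ^3$ \emph{admissible} if $0 \leq a - b \leq I$ and $0 \leq c - a \leq J$. Given such a triple, the upper right height is at least $k$ with probability
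\begin{equation*}
q_k(a, b, c) := p_{a - b,\, c - a}(k - b).
\end{equation*}
Its possible values form the interval $[\max(b, c - I), \min(c, b + J)]$, and each has probability at least $\kappa$.

We will sample this height with one random number for each level $k$. A \emph{noise} is a sequence $u = (u_k)_{k \in \ZZ}$ in $(0, 1]$ such that
\begin{equation}\label{eq:slow}
u_{k+1} \geq u_k - \kappa \qquad \text{for all } k \in \ZZ.
\end{equation}
Define $\Theta(a, b, c; u) := \max\{k: u_k \leq q_k(a, b, c)\}$.

\begin{lemma}\label{lem:rule}
For every noise $u$, the map $\Theta(\cdot\,; u)$ is non-decreasing on admissible triples, and
\begin{equation}\label{eq:level}
\Theta(a, b, c; u) \geq k \quad \Longleftrightarrow \quad u_k \leq q_k(a, b, c).
\end{equation}
In particular, if $u$ is random and each $u_k$ is uniform, then $\Theta(a, b, c; u)$ has the distribution of the upper right height.
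\end{lemma}
\begin{proof}
Suppose that $u_{k+1} \leq q_{k+1}$. Then $q_{k+1} > 0$, so either $q_k = 1$, or $k$ is a possible value and $q_k \geq q_{k+1} + \kappa$. In both cases $u_k \leq q_k$, by \eqref{eq:slow}. This proves \eqref{eq:level}.

It remains to show that $q_k$ is non-decreasing. The inequalities \eqref{eq:monotone} say that $q_k$ does not decrease when we add one to $c$, $a$ or $b$, respectively. So it suffices to join admissible triples $(a, b, c) \leq (a', b', c')$ by such steps through admissible triples. Assume that they differ. If $b < \min(b', a)$ we raise $b$, and if $c < \min(c', a + J)$ we raise $c$. Otherwise $b \in \{b', a\}$ and $c \in \{c', a + J\}$. This forces $a < a'$ and makes $(a + 1, b, c)$ admissible.
\end{proof}

We say that a vertex \emph{pushes} if $j_2 = \min(J, i_1 + j_1)$, and that it \emph{holds} if $i_2 = \min(I, i_1 + j_1)$. Whatever its inputs are, it pushes if all $u_k \leq \kappa$, and it holds if all $u_k > 1 - \kappa$.

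\subsection{The model with infinitely many particles}\label{sec:infinite}
Let $\{U_t(x)\}$ be i.i.d.\ uniform variables, each regarded as a noise that is constant in $k$. For such a noise, $\Theta$ commutes with adding a constant to all heights. The \emph{current} $K_t(x)$ is the number of lines that leave $(x, t)$ to the right. The update rule is
\begin{equation}\label{eq:update}
K_t(x) = \Theta\big(g_t(x), 0, g_t(x) + K_t(x-1); U_t(x)\big), \qquad g_{t+1}(x) = g_t(x) + K_t(x-1) - K_t(x).
\end{equation}
If $[x, y]$ contains $s$ particles and $\bar{s}$ holes at time $t$, then
\begin{equation}\label{eq:pushhold}
K_t(y) = \begin{cases}
\min(J, K_t(x-1) + s) & \text{if all vertices of $[x, y] \times \{t\}$ push},\\
\max(0, K_t(x-1) - \bar{s}) & \text{if all vertices of $[x, y] \times \{t\}$ hold}.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:local}
Fix $g_t \in \GG$, $x \in \ZZ$ and $n \geq 1$. With probability at least $1 - (1 - \kappa^{2J})^n$, the value of $K_t(x)$ computed by \eqref{eq:update} from $K_t(x - 2Jn)$ is the same for all values of $K_t(x - 2Jn)$.
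\end{lemma}
\begin{proof}
A block of $2J$ sites has at least $J$ particles or at least $J$ holes. By \eqref{eq:pushhold}, with probability at least $\kappa^{2J}$ its outgoing current does not depend on its incoming current. These events are independent for disjoint blocks.
\end{proof}

Thus \eqref{eq:update} almost surely has a unique solution on $\ZZ$. It is the limit, as $n \to \infty$, of the solutions started from $K_t(-n) = 0$. This defines $\TT$, and Lemma \ref{lem:local} shows that $\TT$ is Feller.

\subsection{The basic coupling}
In the \emph{basic coupling}, several copies of the model use the same variables $U_t(x)$. By Lemma \ref{lem:local}, the coupled process $(g_t, g_t')$ is Feller, and $\EE|K_0(0) - K_0'(0)|$ is a continuous function of the initial pair. Define
\begin{equation}\label{eq:annihilation}
A_t(x) := |g_t(x) - g'_t(x)| + |K_t(x-1) - K'_t(x-1)| - |g_{t+1}(x) - g'_{t+1}(x)| - |K_t(x) - K'_t(x)|,
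\end{equation}
the number of discrepancies that disappear at $(x, t)$. For an integer $C \geq 0$, define the closed set
\begin{equation*}
\BB_C := \Big\{(g, g') \in \GG^2: \Big|\sum_{z = x}^y \big(g(z) - g'(z)\big)\Big| \leq C \text{ for all } x \leq y\Big\}.
\end{equation*}

\begin{lemma}\label{lem:basic}
Under the basic coupling, $A_t(x) \geq 0$, and the sets $\BB_C$ and $\{g \leq g'\}$ are preserved.
\end{lemma}
\begin{proof}
Let $\alpha, \beta, \gamma$ be the differences between the two copies of the heights $a, b, c$ at a vertex, and let $\delta$ be the difference at the upper right face. By Lemma \ref{lem:rule}, $\delta$ lies in the convex hull of $\alpha, \beta, \gamma$. The convex function $f(s) = |s - \beta| + |s - \gamma|$ satisfies $f(\beta) = f(\gamma) \leq f(\alpha)$. Hence $A_t(x) = f(\alpha) - f(\delta) \geq 0$.

Now start both copies of a row from $K_t(-n) = K'_t(-n) = 0$. A pair lies in $\BB_C$ exactly when its height difference takes values in an interval of length $C$. By the bound on $\delta$, the height differences in the next row lie in the same interval. Also, $A_t(x) \geq 0$ and conservation of lines show that ordered inputs at a vertex give ordered outputs. Letting $n \to \infty$ completes the proof.
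\end{proof}

\section{A convex order inequality}\label{sec:convex}
In this section we isolate the argument behind \eqref{eq:idea}. Let $V$ be a finite set, let $M \geq 1$ be an integer, and let $\XX \subseteq \ZZ^V$ be invariant under adding integer constants. The \emph{shape} of $h \in \XX$ is its class modulo constants, and we assume that there are finitely many shapes. Let $\Phi: \XX \to \XX$ be a random map such that $|\Phi(h) - h|$ is bounded by a deterministic constant, and let $\Phi_1, \Phi_2, \dots$ be independent copies of it. We make three assumptions.
\begin{enumerate}[leftmargin=3em, label=(H\arabic*)]
\item\label{H1} Almost surely, $\Phi$ is non-decreasing and $\Phi(h + M) = \Phi(h) + M$ for all $h$.
\item\label{H2} For each $h$, $\Phi(h + 1)$ and $\Phi(h) + 1$ have the same distribution. Hence the shape evolves as a Markov chain.
\item\label{H3} The shape chain has a unique stationary distribution $\pi$. If $h \leq h' \leq h + M$, then with positive probability $\Phi_n \cdots \Phi_1(h') - \Phi_n \cdots \Phi_1(h)$ equals the constant $0$ or the constant $M$ for some $n$.
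\end{enumerate}
Let $X \in \XX$ be independent of the maps, with shape distributed as $\pi$, and with its value at a fixed site uniform on $\{0, \dots, M-1\}$ given the shape. By \ref{H2}, $X$ and $\Phi(X)$ have the same distribution modulo adding multiples of $M$.

Call $\Psi: \XX^2 \to \mathbb{R}$ \emph{submodular} if $\Psi(h + M, h' + M) = \Psi(h, h')$ for all $h, h'$, and
\begin{equation}\label{eq:submodular}
\Psi(h_1, h_1') + \Psi(h_2, h_2') \leq \Psi(h_1, h_2') + \Psi(h_2, h_1') \qquad \text{whenever } h_1 \leq h_2 \text{ and } h_1' \leq h_2'.
\end{equation}
Set $Q\Psi(h, h') := \EE \Psi(\Phi(h), \Phi(h'))$. By \ref{H1}, $Q\Psi$ is submodular whenever $\Psi$ is.

\begin{prop}\label{prop:convex}
Assume \ref{H1}--\ref{H3}. Let $(Y, Y')$ be a random element of $\XX^2$ such that $Y \leq Y' \leq Y + M$ and
\begin{equation}\label{eq:onestep}
\EE \Psi(Y, Y') \leq \EE\, Q\Psi(Y, Y') \qquad \text{for all submodular } \Psi.
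\end{equation}
Then there is a Bernoulli variable $\beta$, independent of $X$, such that for all $v, w \in V$,
\begin{equation*}
Y'(v) - Y(w) \cx X(v) - X(w) + M\beta.
\end{equation*}
\end{prop}
\begin{proof}
Take the $\Phi_n$ independent of $(Y, Y')$, and let $Y_n, Y_n'$ be the images of $Y, Y'$ under $\Phi_n \cdots \Phi_1$. By \ref{H1}, $Y_n \leq Y_n' \leq Y_n + M$. So, modulo adding the same multiple of $M$ to both entries, $(Y_n, Y_n')$ is a finite Markov chain. By \ref{H1} and \ref{H3}, there is almost surely a $\beta \in \{0, 1\}$ such that $Y_n' = Y_n + M\beta$ for all large $n$.

For convex $\phi$, the function $\Psi(h, h') := \phi(h'(v) - h(w))$ is submodular. Applying \eqref{eq:onestep} to $Q^n \Psi$ shows that $\EE \Psi(Y_n, Y_n') = \EE\, Q^n\Psi(Y, Y')$ is non-decreasing in $n$. Therefore
\begin{equation*}
\EE \phi\big(Y'(v) - Y(w)\big) \leq \EE\Big[\frac{1}{n} \sum_{k = 0}^{n-1} \phi\big(Y_k'(v) - Y_k(w)\big)\Big].
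\end{equation*}
The empirical distribution of the shapes of $Y_0, \dots, Y_{n-1}$ converges almost surely to $\pi$. Hence the average on the right converges almost surely to $\int \phi(h(v) - h(w) + M\beta)\, \pi(dh)$. Bounded convergence gives the claim, with a copy of $\beta$ that is independent of $X$.
\end{proof}

\section{The model on a ring and existence at every density}\label{sec:ring}
Throughout this section,
\begin{equation*}
m := \lceil 1/\kappa \rceil, \qquad R := I + m, \qquad M := 2R + I = 3I + 2m.
\end{equation*}
Our goal is the following result.

\begin{prop}\label{prop:existence}
For every $\rho \in [0, I]$ there is $\nu \in \II \cap \PP$ under which $S_n \cx Z_1 + \dots + Z_n$ for all $n$. Here the $Z_i$ are i.i.d., take values in $\{-R, M - R\}$ and have mean $\rho$. In particular, $\nu$ has density $\rho$.
\end{prop}

\subsection{Noise that depends on the height}
Let $(\xi_k)_{k \in \ZZ/M\ZZ}$ be i.i.d.\ with distribution function
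\begin{equation*}
\mathbb{P}(\xi_k \leq s) = \frac{s}{\min(1, s + \kappa)}, \qquad s \in [0, 1].
\end{equation*}
This function is continuous and strictly increasing. Define the $M$-periodic sequence
\begin{equation}\label{eq:noise}
u_k := \max_{0 \leq l < m} (\xi_{k - l} - l\kappa), \qquad k \in \ZZ.
\end{equation}

\begin{lemma}\label{lem:noise}
Almost surely \eqref{eq:noise} is a noise, and each $u_k$ is uniform on $[0, 1]$.
\end{lemma}
\begin{proof}
We have $0 < \xi_k \leq u_k \leq 1$. Every term of the maximum defining $u_k - \kappa$ appears in the one defining $u_{k+1}$, except for $\xi_{k - m + 1} - m\kappa \leq 0$. This gives \eqref{eq:slow}. Since $m \leq M$, for $s \in [0, 1]$ we have
\begin{equation*}
\mathbb{P}(u_k \leq s) = \prod_{l = 0}^{m-1} \frac{\min(1, s + l\kappa)}{\min(1, s + (l+1)\kappa)} = s. \qedhere
\end{equation*}
\end{proof}

Fix integers $0 < \ell < N$ and put $P := \ell I$. Consider $P$ particles shared between a ring of $N$ sites and a carrier of capacity $J$. The carrier visits the sites $1, \dots, N$ in cyclic order. At each visit, the contents $(i_1, j_1)$ of the site and the carrier are replaced by $(i_2, j_2)$ with probability $\LL(i_1, j_1; i_2, j_2)$. A \emph{turn} consists of one visit to each of $1, \dots, N$.

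In terms of heights seen from the carrier, take $V = \{0, \dots, N\}$ and
\begin{equation*}
\XX := \big\{h \in \ZZ^V: 0 \leq h(v-1) - h(v) \leq I \text{ for } 1 \leq v \leq N, \quad 0 \leq h(N) - h(0) + P \leq J\big\}.
\end{equation*}
The $v$-th site ahead of the carrier contains $h(v-1) - h(v)$ particles, and the carrier contains the remaining $h(N) - h(0) + P$. One visit is described by the random map
\begin{equation}\label{eq:Phi}
\Phi(h) := \Big(h(1), \dots, h(N),\ \Theta\big(h(0) - P,\, h(1) - P,\, h(N);\, u\big)\Big),
\end{equation}
with $u$ as in \eqref{eq:noise}. By Lemmas \ref{lem:rule} and \ref{lem:noise}, $\Phi$ satisfies \ref{H1} and \ref{H2}.

\begin{lemma}\label{lem:merge}
The map \eqref{eq:Phi} satisfies \ref{H3}.
\end{lemma}
\begin{proof}
At each visit, with positive probability all $\xi_k \leq \kappa$ and every copy pushes. Likewise, with positive probability all $\xi_k > 1 - \kappa$ and every copy holds.

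We first merge the shapes. Hold during one turn. Since $P < NI$, this empties the carrier by \eqref{eq:pushhold}. Then, for $x = 1, \dots, N - \ell$ in order, perform $I$ turns that push at $x$ and hold elsewhere. The sites $x + 1, \dots, N$ have total capacity at least $P$, so the carrier is empty after each of these turns, and $x$ is empty after the last one. In the end the sites $N - \ell + 1, \dots, N$ are full and everything else is empty. We call this shape the \emph{jam}. It is reached from every shape, so $\pi$ is unique. Moreover, a pair $h \leq h' \leq h + M$ has been taken to a pair of jams with $h' = h + \delta$ for a constant $\delta \in [0, M]$.

Suppose that $1 \leq \delta \leq M - m$. We show that $\delta$ can be decreased by one. Consider a visit to a site $x$ that is occupied in the lower copy, with both carriers empty, and at which the lower right heights are $b$ and $b + \delta$. With positive probability, $\xi_k \leq \kappa$ for $b + 1 - m < k \leq b + 1$ and $\xi_k > 1 - \kappa$ for all other residues. Then
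\begin{equation*}
u_{b+1} \leq \kappa, \qquad u_{b+2} > 1 - \kappa, \qquad u_{b + \delta + 1} > 1 - \kappa.
\end{equation*}
By \eqref{eq:level}, the lower carrier picks up exactly one particle and the upper carrier picks up none. If $x + 1$ has a hole in the lower copy and we hold at the following visits, that particle moves from $x$ to $x + 1$. The height difference at this bond drops by one, and at the other bonds it does not change.

Use such moves to take one particle of the lower copy from $N$ to $1$, and on to $N - \ell$. Then move one particle from $x$ to $x + 1$ for $x = N - 1, N - 2, \dots, N - \ell$. Every bond of the ring is crossed exactly once, so its height difference is still $\delta$ when it is crossed. Both copies end as jams, with difference $\delta - 1$. Repeating this leads to $\delta = 0$. If instead $M - m < \delta < M$, apply the same argument to the pair $(h', h + M)$, whose difference is less than $m \leq M - m$.
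\end{proof}

\subsection{Comparing the interface with its shift}
Let $X$ be as in Section \ref{sec:convex}. On the ring we write $S_n := X(0) - X(n)$ for $0 \leq n \leq N$.

\begin{lemma}\label{lem:ring}
There is a variable $Z \in \{-R, M - R\}$, independent of $X$, such that $S_{n+1} \cx S_n + Z$ for $0 \leq n < N$.
\end{lemma}
\begin{proof}
Let $X_1 := \Phi_1(X)$ and take $(Y, Y') := (X_1, X + R)$. By \eqref{eq:Phi}, $0 \leq X - X_1 \leq I$. Hence
\begin{equation}\label{eq:gap}
R \leq Y' - Y \leq R + I = M - R.
\end{equation}
We verify \eqref{eq:onestep}. The last coordinate of $\Phi(h)$ lies in $[h(N) - I, h(N)]$. By \eqref{eq:level} and \eqref{eq:noise}, it therefore depends only on the $\xi_k$ with $h(N) - R < k \leq h(N)$. By \eqref{eq:gap}, these sets of indices for $h = Y$ and $h = Y'$ are disjoint modulo $M$. So $\Phi_2(Y)$ and $\Phi_2(Y')$ are independent given $(Y, Y')$.

Let $\Psi$ be submodular and set $\psi(h, h') := \EE \Psi(\Phi(h), h' + R)$, which is again submodular. Let $\widetilde{X}_1$ be a conditionally independent copy of $X_1$ given $X$. The independence just proved and \ref{H2} give
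\begin{equation*}
\EE\, Q\Psi(Y, Y') = \EE \psi(X_1, \widetilde{X}_1).
\end{equation*}
Since $X$ and $X_1$ have the same distribution modulo multiples of $M$,
\begin{equation*}
\EE \Psi(Y, Y') = \EE \psi(X, X) = \EE \psi(X_1, X_1).
\end{equation*}
The vectors $X_1$ and $\widetilde{X}_1$ differ only in their last coordinate, so they are ordered. By \eqref{eq:submodular},
\begin{equation*}
\psi(X_1, X_1) + \psi(\widetilde{X}_1, \widetilde{X}_1) \leq \psi(X_1, \widetilde{X}_1) + \psi(\widetilde{X}_1, X_1).
\end{equation*}
Taking expectations proves \eqref{eq:onestep}.

Apply Proposition \ref{prop:convex} with $v = 0$ and $w = n$. Since $Y'(0) - Y(n) = R + X(0) - X(n+1)$, the lemma follows with $Z = M\beta - R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:existence}]
Adding an independent variable preserves the convex order. So Lemma \ref{lem:ring} gives
\begin{equation}\label{eq:ringbound}
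S_n \cx Z_1 + \dots + Z_n, \qquad 1 \leq n \leq N,
\end{equation}
for independent copies $Z_i$ of $Z$. The convex order implies equality of means, so $N \EE Z = \EE S_N \in [P - J, P]$. Let $N \to \infty$ with $P/N \to \rho$. Then $\EE Z \to \rho$.

Run the stationary shape chain for all times in $\ZZ$. Let $\mathsf{g}(n)$ be the number of particles left at the site visited at step $n$, and let $\nu^N \in \PP$ be the distribution of $(\mathsf{g}(n))_{n \in \ZZ}$. The shape at any time is the list of the last $N$ values of $\mathsf{g}$, so \eqref{eq:ringbound} holds under $\nu^N$. Any limit point $\nu \in \PP$ of the measures $\nu^N$ satisfies the asserted inequality. In particular $\Var_\nu(S_n) \leq M^2 n/4$, and by the ergodic theorem $\nu$ has density $\rho$.

It remains to prove that $\nu \in \II$. Given $(\mathsf{g}(n))_{n \leq 0}$, we can sample $\mathsf{g}(1), \dots, \mathsf{g}(N)$ by applying \eqref{eq:update} on $[1, N]$ to $g_0(x) = \mathsf{g}(x - N)$, with $K_0(0)$ equal to the content of the carrier. The kernel $\TT$ does the same with a different value of $K_0(0)$. Hence, if $f$ depends only on the sites in $(N - r, N]$, Lemma \ref{lem:local} gives
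\begin{equation*}
\Big|\int f \, d\nu^N - \int \TT f \, d\nu^N\Big| \leq 2 \|f\|_\infty (1 - \kappa^{2J})^{\lfloor (N - r)/(2J) \rfloor}.
\end{equation*}
By translation invariance this holds for every function of $r$ consecutive sites. Since $\TT$ is Feller, $\nu \TT = \nu$.
\end{proof}

\section{Coupling and proof of Theorems \ref{thm:main} and \ref{thm:concentration}}\label{sec:coupling}
\subsection{Translation invariant distributions}
We begin with the analogue of \cite[Corollary 3.9]{Agg20} for our models.

\begin{lemma}\label{lem:ordered}
Let $\lambda$ be a translation invariant stationary distribution of the basic coupling. Then $\lambda(g \leq g' \text{ or } g \geq g') = 1$. If also $\lambda(\BB_C) = 1$ for some $C$, then $\lambda(g = g') = 1$.
\end{lemma}
\begin{proof}
Start the coupled process from $\lambda$. Taking expectations in \eqref{eq:annihilation} gives $\EE A_t(x) = 0$. Hence almost surely all $A_t(x)$ vanish.

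Suppose that, for some $r$, with positive probability $g_0 - g_0'$ takes both signs on $[1, r]$. On this event both configurations have a hole. By Poincar\'e recurrence, both have infinitely many holes to the left of the origin. Put $t_0 := Ir$ and choose $n$ such that, with positive probability, both also have at least $Jt_0$ holes in $[-n, 0]$. Independently of this, with positive probability the variables $U_t(x)$ with $t < t_0$ make both copies hold on $[-n, 0]$ and push on $[1, r]$.

At most $J$ particles enter $[-n, 0]$ in each step, so \eqref{eq:pushhold} gives $K_t(0) = K_t'(0) = 0$ for $t < t_0$. Let $s, s'$ be the initial numbers of particles in $[1, r]$. By \eqref{eq:pushhold} again,
\begin{equation*}
K_t(r) = \min\big(J, (s - Jt)^+\big), \qquad K_t'(r) = \min\big(J, (s' - Jt)^+\big),
\end{equation*}
and $[1, r]$ is empty in both copies at time $t_0$. Thus $\sum_{t < t_0} |K_t(r) - K_t'(r)| = |s - s'|$. Summing \eqref{eq:annihilation} yields the contradiction
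\begin{equation*}
\sum_{t < t_0} \sum_{x = 1}^r A_t(x) = \sum_{x = 1}^r |g_0(x) - g_0'(x)| - |s - s'| > 0.
\end{equation*}
This proves the first claim. An ordered pair in $\BB_C$ differs at finitely many sites, and by translation invariance almost surely at none.
\end{proof}

From now on, let $\nu_\rho$ be a measure provided by Proposition \ref{prop:existence}.

\begin{prop}\label{prop:convergence}
Let $\mu \in \PP$ have density $\rho$, and start the basic coupling from $\mu \otimes \nu_\rho$. Then $\EE|g_t(0) - g_t'(0)| \to 0$ as $t \to \infty$.
\end{prop}
\begin{proof}
By \eqref{eq:annihilation} and Lemma \ref{lem:basic}, $\EE|g_t(0) - g_t'(0)|$ is non-increasing in $t$ for every translation invariant initial pair.

Partition $\ZZ$ into blocks of length $n$, with an independent uniform offset. In each block, add particles to $g_0$ or delete particles from it, leftmost first, until it has as many as $g_0'$ has there. Call the result $\widetilde{g}_0$. The triple $(g_0, \widetilde{g}_0, g_0')$ is translation invariant, $(\widetilde{g}_0, g_0') \in \BB_{2In}$, and
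\begin{equation*}
\varepsilon_n := \EE|g_0(0) - \widetilde{g}_0(0)| = \frac{1}{n} \EE\Big|\sum_{x = 1}^n \big(g_0(x) - g_0'(x)\big)\Big| \longrightarrow 0 \qquad \text{as } n \to \infty.
\end{equation*}
Run the three copies under the basic coupling. A limit point of the Ces\`aro averages of the distributions of $(\widetilde{g}_t, g_t')$ is stationary, translation invariant and supported on $\BB_{2In}$. By Lemma \ref{lem:ordered} it is supported on the diagonal. So the non-increasing sequence $\EE|\widetilde{g}_t(0) - g_t'(0)|$ tends to zero. Hence $\lim_{t \to \infty} \EE|g_t(0) - g_t'(0)| \leq \varepsilon_n$ for every $n$.
\end{proof}

\subsection{Coupling a stationary distribution with its shift}
\begin{prop}\label{prop:invariant}
We have $\II \subseteq \PP$.
\end{prop}
\begin{proof}
Let $\nu \in \II$ and start the basic coupling from $(g_0, \tau g_0) \in \BB_I$, where $g_0 \sim \nu$. Let $\lambda$ be a limit point of the Ces\`aro averages in time. It is stationary, it is supported on $\BB_I$, and its marginals are $\nu$ and $\nu \circ \tau^{-1}$. We will show that $\lambda(g = g') = 1$.

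Start from $\lambda$ and set $f(x) := \EE|K_0(x) - K_0'(x)|$. By stationarity, $f(x-1) - f(x) = \EE A_0(x) \geq 0$. Average the distributions of $(\tau_{-y} g_0, \tau_{-y} g_0')$ over $1 \leq y \leq n$. Any limit point as $n \to \infty$ is stationary, translation invariant and supported on $\BB_I$. By Lemma \ref{lem:ordered} it is supported on the diagonal. Since $\EE|K_0(0) - K_0'(0)|$ is continuous in the initial pair, $\frac{1}{n} \sum_{y = 1}^n f(-y) \to 0$. As $f$ is non-negative and non-increasing, it vanishes identically.

Thus almost surely $K_t(x) = K_t'(x)$ for all $x$ and $t$, so $g_t - g_t'$ does not depend on $t$. Fix $x$ and let $W := [x - 2IJ, x - 1]$. If $g_0$ has at least $IJ$ holes in $W$, consider the event that the vertices hold on $W$ and push at $x$ for $I$ steps. On it, $K_t(x-1) = K_t'(x-1) = 0$ for $t < I$, and so $g_I(x) = g_I'(x) = 0$. Otherwise $g_0$ has at least $IJ$ particles in $W$, and we push on $W$ and hold at $x$. Then $K_t(x-1) = K_t'(x-1) = J$ for $t < I$, and so $g_I(x) = g_I'(x) = I$. In either case the event has positive probability given $(g_0, g_0')$. Hence $g_0(x) = g_0'(x)$ almost surely.
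\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:convergence} shows that $\mu \TT^t \to \nu_\rho$ for every $\mu \in \PP$ of density $\rho$. In particular, $\nu_\rho$ is the only element of $\II \cap \PP$ with that density.

For $\rho \leq \rho'$, start the basic coupling from ordered product measures of these densities. By Lemma \ref{lem:basic}, in the limit we obtain a coupling of $\nu_\rho$ and $\nu_{\rho'}$ with $g \leq g'$. Under it $\mathbb{P}(g(x) \neq g'(x)) \leq \rho' - \rho$, which gives monotonicity and continuity.

If $\mu$ is a product measure of density $\rho$, then $\mu \TT^t$ is a factor of an i.i.d.\ sequence and hence is mixing. For cylinder events $E$ and $F$, Proposition \ref{prop:convergence} gives $\mu \TT^t(E \cap \tau_x F) \to \nu_\rho(E \cap \tau_x F)$ uniformly in $x$. So $\nu_\rho$ is mixing.

Finally, let $\nu \in \II$. By Proposition \ref{prop:invariant}, $\nu \in \PP$. Conditioning on $\lim_n S_n/n$, write $\nu = \int \mu_\rho \, \gamma(d\rho)$, where $\mu_\rho \in \PP$ has density $\rho$. Then
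\begin{equation*}
\nu = \lim_{t \to \infty} \int \mu_\rho \TT^t \, \gamma(d\rho) = \int \nu_\rho \, \gamma(d\rho).
\end{equation*}
In any such representation, $\gamma$ is the distribution of $\lim_n S_n/n$ under $\nu$. Therefore $\nu$ is extremal exactly when $\gamma$ is a point mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:concentration}]
The variables $Z_i$ of Proposition \ref{prop:existence} have mean $\rho$ and lie in an interval of length $M$. Taking $\phi(s) = (s - \rho n)^2$ gives the variance bound. Taking $\phi(s) = e^{\theta(s - \rho n)}$ and using Hoeffding's lemma gives $\EE e^{\theta(S_n - \rho n)} \leq e^{\theta^2 M^2 n/8}$ for all real $\theta$. The tail bound follows from Markov's inequality.
\end{proof}

\section{Growth models and proof of Theorem \ref{thm:growth}}\label{sec:growth}
In this section we apply Proposition \ref{prop:convex} on a torus, with $M = I$. Heights now change by one unit at a time, so different residues modulo $I$ can use separate clocks.

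After rescaling time we may assume that $c_\pm \leq 1/2$. Fix $N \geq 2$ and set
\begin{equation*}
c^N_\pm(h) := c_\pm(h) + \frac{1}{N} \mathbf{1}\big\{h \pm \mathbf{1}_{\{0\}} \in \Omega\big\}.
\end{equation*}
The added indicators satisfy \eqref{eq:growthmono}, so $c^N_\pm$ do as well. Fix integers $0 < P_i < NI$ and let
\begin{equation*}
\XX := \big\{h \in \Omega: h(x + Ne_i) = h(x) - P_i \text{ for all } x \text{ and } i\big\}.
\end{equation*}
This set contains $x \mapsto -\sum_i \lfloor P_i x_i/N \rfloor$. We identify its elements with their restrictions to $V := \{0, \dots, N-1\}^d$. To raise or lower $h$ at $x$ means to do so, by one, on all of $x + N\ZZ^d$.

Choose independently and uniformly a site $x \in V$, a residue $k \in \ZZ/I\ZZ$, a sign $\sigma \in \{+, -\}$ and a number $u \in (0, 1)$. If
\begin{equation*}
h(x) \equiv k \pmod{I} \qquad \text{and} \qquad u \leq c^N_\sigma(\tau_x h),
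\end{equation*}
let $\Phi(h)$ be $h$ raised or lowered at $x$, according to $\sigma$. Otherwise let $\Phi(h) = h$. The order $h \leq h'$ could only be broken when $h(x) = h'(x)$, and then \eqref{eq:growthmono} preserves it. So \ref{H1} holds. Since $k$ is uniform, \ref{H2} holds too, and each move has probability $c^N_\pm(\tau_x h)/(2IN^d)$.

\begin{lemma}\label{lem:mergegrowth}
The map $\Phi$ satisfies \ref{H3}.
\end{lemma}
\begin{proof}
We first claim that if $h \leq f$ are distinct elements of $\XX$, then $h$ can be raised within $\XX$ at some $x$ with $h(x) < f(x)$. If $h(x) < f(x)$ and $h$ cannot be raised at $x$, then for some $i$ either $h(x - e_i) = h(x)$ or $h(x + e_i) = h(x) - I$. Since $f \in \Omega$, we have $h < f$ at this neighbor too. If the claim failed, following such neighbors would give a non-empty path from some $x$ to a point of $x + N\ZZ^d$. Let $n_i^\pm$ be its number of steps $\pm e_i$. Computing the change of $h$ along the path in two ways gives $I \sum_i n_i^+ = \sum_i (n_i^+ - n_i^-) P_i/N$. That is,
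\begin{equation*}
\sum_{i = 1}^d \big(n_i^+ (NI - P_i) + n_i^- P_i\big) = 0,
\end{equation*}
which is impossible.

Any raise of $h$ at $x$ that stays in $\XX$ is performed by $\Phi$ with positive probability: take this $x$, $k \equiv h(x)$, $\sigma = +$ and $u \leq 1/N$. Such a step can change another copy only by raising it at $x$. The set $\XX$ is closed under maxima, so it has a largest element $h^*$ with $h^*(0) = 0$. By the claim, we can raise $h$ to $h^* + h(0)$ and then $h'$ to $h^* + h'(0)$ without ever choosing $x = 0$. During the second stage the first copy does not move, by maximality. Hence $\pi$ is unique, and a pair $h \leq h' \leq h + I$ can be taken to one with $h' = h + \delta$ for a constant $\delta \in [0, I]$.

If $0 < \delta < I$, use the claim to raise $h$ to $h + 1$ one site at a time. At each chosen site $h'(x) - h(x) = \delta \not\equiv 0 \pmod{I}$, so $h'$ does not move. Repeating this leads to $\delta = 0$.
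\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $X$ be as in Section \ref{sec:convex}, fix $i$, and take $(Y, Y') := (X, \tau_{-e_i} X)$. Then $Y \leq Y' \leq Y + I$.

We claim that $\Phi$ never moves both $Y$ and $Y'$. For both to move, their residues at the chosen site $x$ must agree, so $X(x - e_i) - X(x) \in \{0, I\}$. If this increment is $0$, then $Y$ cannot be raised at $x$ and $Y'$ cannot be lowered at $x$. If it is $I$, then $Y$ cannot be lowered and $Y'$ cannot be raised. Both copies use the same sign $\sigma$, so the claim follows.

Let $\Psi$ be submodular and set $\psi(h, h') := \Psi(h, \tau_{-e_i} h')$, which is again submodular. The variables $\Phi(\tau_{-e_i} h)$ and $\tau_{-e_i} \Phi(h)$ have the same distribution. With the claim, this gives the first equality in
\begin{align*}
\EE\, Q\Psi(Y, Y') &= \EE\big[\psi(\Phi(X), X) + \psi(X, \Phi(X)) - \psi(X, X)\big]\\
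&\geq \EE \psi(\Phi(X), \Phi(X)) = \EE \psi(X, X) = \EE \Psi(Y, Y').
\end{align*}
The inequality holds by \eqref{eq:submodular}, because $X$ and $\Phi(X)$ are ordered. Thus Proposition \ref{prop:convex} provides a Bernoulli variable $\beta_i$, independent of $X$, such that
\begin{equation}\label{eq:growthstep}
X(v - e_i) - X(w) \cx X(v) - X(w) + I\beta_i.
\end{equation}
By periodicity of the increments, this holds for all $v, w \in \ZZ^d$.

Since $\pi$ is unique, it is translation invariant. Comparing means in \eqref{eq:growthstep} gives $\EE \beta_i = P_i/(NI)$. Put $D(x) := X(0) - X(x)$. Then \eqref{eq:growthstep} and its negative read
\begin{equation*}
D(x \pm e_i) \cx D(x) \pm I\beta_i \qquad \text{for all } x \in \ZZ^d.
\end{equation*}
Iterating along a shortest path from $0$ to $x$ yields \eqref{eq:binomial} for $X$, with $P_i/N$ in place of $\rho_i$.

Let $N \to \infty$ with $P_i/N \to \rho_i$, and let $\nu$ be a limit point of the distributions of the increments of $X$. It is translation invariant and satisfies \eqref{eq:binomial}. Let $\mathcal{L}$ and $\mathcal{L}^N$ be the generators on $\ZZ^d$ with rates $c_\pm$ and $c_\pm^N$. For a local function $F$ of the increments, stationarity of $\pi$ gives $\EE \mathcal{L}^N F(X) = 0$ when $N$ is large. Moreover, $\mathcal{L}^N F \to \mathcal{L} F$ uniformly. Hence $\int \mathcal{L} F \, d\nu = 0$ for all local $F$, which means that $\nu$ is stationary \cite[Proposition I.2.13]{Lig85}.

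The variance bound is immediate from \eqref{eq:binomial}. As in the proof of Theorem \ref{thm:concentration},
\begin{equation*}
\nu\big(|h(0) - h(x) - \rho \cdot x| \geq r\big) \leq 2 \exp\Big(-\frac{2r^2}{I^2 \|x\|_1}\Big),
\end{equation*}
and the last assertion follows from the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:misanthrope}]
Write $g(x) = h(x-1) - h(x)$. A jump from $0$ to $1$ raises $h(0)$, and a jump from $1$ to $0$ lowers it. So the process is the growth model with
\begin{equation*}
c_+(h) = r_+ \mathsf{b}(g(0), g(1)), \qquad c_-(h) = r_- \mathsf{b}(g(1), g(0)).
\end{equation*}
If $h \leq h'$ and $h(0) = h'(0)$, then $g(0) \leq g'(0)$ and $g(1) \geq g'(1)$. Hence \eqref{eq:growthmono} holds.

For each $\rho \in [0, I]$, Theorem \ref{thm:growth} gives a translation invariant stationary distribution $\nu$ under which $S_n/n \to \rho$ almost surely. By Choquet's theorem, $\nu$ is a mixture of extreme points of the set of translation invariant stationary distributions. Almost all of them have density $\rho$, so $\rho \in \mathcal{R}$. If $r_+$, $r_-$ and $\mathsf{b}(1, I-1)$ are positive, there is only one such extreme point by \cite[Proposition 3.1]{BGRS06}. It therefore equals $\nu$ and satisfies the variance bound.
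\end{proof}

\end{document}
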